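\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ws}{\mathrm{ws}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

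\title[Hecke orbits of rational points]{Hecke orbits of rational points on the universal abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field and $X$ a subvariety of the universal abelian variety with level structure. We intersect $X$ with the union of the generalised Hecke orbits of \emph{all} $K$-rational points and prove that, outside the weakly special locus of $X$, the intersection consists of points of bounded degree. For large level we deduce that a curve which is not weakly special meets this union in a finite set. This is a Mordell--Lang theorem in which the base point of the orbit is free to move. The main tool is an isogeny estimate for semistable abelian varieties in which no height appears.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be the moduli space of principally polarised abelian varieties of dimension $g$ with symplectic level $4$ structure, and let $\cA\to S$ be the universal family. Both are defined over $\Q(i)$, and we fix a locally closed embedding of $\cA$ in a projective space. A point $y\in\cA(\Qbar)$ consists of a principally polarised abelian variety $(B,\lambda)$, a level structure and a point $Q\in B(\Qbar)$.

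Fix a number field $K$ containing $i$ and a finite set $\Sigma$ of finite places of $K$. We call $\cH(K,\Sigma)$ the set of those $y$ for which there are
\begin{itemize}
\item an abelian variety $A$ over $K$, with semistable reduction outside $\Sigma$,
\item a point $P\in A(K)$, an isogeny $\varphi:A\to B$ over $\Qbar$ and an integer $m\geq1$,
\end{itemize}
such that $mQ=\varphi(P)$. The primes of bad reduction of $A$ are unrestricted, and $\varphi$ need not respect polarisations. If $\Sigma$ contains the places above $2$, then $\cH(K,\Sigma)$ contains the generalised Hecke orbit, in the sense of Pink \cite{Pink}, of every point of $\cA(K)$.

The intersection of a subvariety with a \emph{single} orbit is the subject of conjectures of Andr\'e, Pink and Zannier, which predict that it is governed by weakly special subvarieties (see \cite{Pink} for this notion). Powers of the modular curve were treated by Habegger and Pila \cite{HP12}, curves in $S$ by Orr \cite{Orr15}, and curves in $\cA$ by Gao \cite{GaoAPZ} and Dill \cite{Dill}. Richard and Yafaev \cite{RY} settled Shimura varieties of abelian type, and a proof for subvarieties of $\cA$ defined over $\Qbar$ has just appeared in \cite{Hyb}.

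In the Mordell--Lang theorem, on the other hand, one takes the division points of all rational points at once. Its counterpart for $\cA$ does not reduce to the case of one orbit, because no analogue of the Mordell--Weil theorem is available. The problem of letting the base point move was raised by Pila \cite{PilaFermat} for powers of the modular curve, and he treated the case in which the largest of the isogeny degrees is prime. Masser and Zannier \cite{MZ} also let the base point vary, and their conclusions hold for most base points when these are counted by height. We prove a statement that holds for all of them, in every dimension.

For a closed subvariety $X\subseteq\cA$ defined over $K$, let $X^{\ws}$ be the set of points of $X(\Qbar)$ having a conjugate over $K$ on some weakly special subvariety of positive dimension contained in $X$.

\begin{theorem}\label{main}
Let $X\subseteq\cA$ be a closed subvariety, defined over $K$ by forms of degree at most $\delta$. There is a constant $D$, depending only on $g$, $K$, $\Sigma$ and $\delta$, such that
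$$
[K(y):K]\leq D
$$
for every $y\in X\cap\cH(K,\Sigma)$ outside $X^{\ws}$.
\end{theorem}

When $X$ lies in one fibre, this is the Kummer-theoretic step by which Raynaud \cite{Ray83} and Hindry \cite{Hindry} reduced the Mordell--Lang conjecture to a question about rational points.

For a single orbit one argues that $B$ has large degree whenever it is far from $A$ in the isogeny class. This comes either from the isogeny estimates of Masser and W\"ustholz \cite{MW}, as in \cite{Orr15}, or from the theorems of Faltings \cite{Fal} on the Galois image of $A$, as in \cite{RY}. In both cases the constants depend on $A$. Removing this dependence would mean bounding rational isogenies uniformly in every dimension.

We get around the difficulty by changing the base point. We show that $B$ is always close, in terms of its degree, to \emph{some} abelian variety defined over a fixed number field, however far that variety may be from $A$.

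\begin{theorem}\label{isog}
There are $\kappa=\kappa(g)$ and a finite extension $K'$ of $K$, depending only on $g$, $K$ and $\Sigma$, with the following property. Let $A$ be an abelian variety of dimension $g$ over $K$, semistable outside $\Sigma$, and let $H\subseteq A(\Qbar)$ be a finite subgroup with $s$ conjugates over $K$. Then $H$ lies in a finite subgroup $H'$ defined over $K'$ with
$$
[H':H]\leq s^{\kappa}.
$$
If $A[n]\subseteq A(K)$, we may also require all points of $(A/H')[n]$ to be defined over $K'$, at the cost of a factor $n^{4g^2}$ in the bound.
\end{theorem}

The proof goes as follows. The subgroup $H$ is a lattice in the adelic Tate module of $A$. We first enlarge it so that, for every $\ell$, it is stable under the elements of the $\ell$-adic Galois image whose eigenvalues are close to $1$. The cost of this is controlled by linear algebra, and an averaging argument takes the place of the independence of the $\ell$-adic images, which is not known uniformly. Next we treat tame inertia at $\ell$. If it moves the lattice at all, it produces at least $\ell-1$ conjugates, while Fontaine--Laffaille theory shows that it moves the lattice only by a bounded power of $\ell$. What is left of the Galois action is killed by a fixed extension. The use of tame inertia goes back to Serre \cite{Serre72}, and the last step is an argument of his from \cite{Serre13}. Theorem \ref{main} then follows by the strategy of Pila and Zannier \cite{PZ}, with $y$ itself as a parameter in the counting.

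As an illustration, let $f$ be a newform of weight $2$, trivial character and squarefree level, whose coefficient field has degree $g\geq4$. The abelian variety $A_f$ is semistable over $\Q$. Suppose that it is geometrically isogenous to the Jacobian of a curve. Then, unless it lies in a fixed proper closed subset of the moduli space, the curve is defined over a number field whose degree is bounded in terms of $g$ alone, whatever the level of $f$. This is the following statement, applied to the Torelli locus.

\begin{theorem}\label{generic}
Let $V\subsetneq S$ be an irreducible Hodge generic subvariety defined over $\Qbar$. There is a dense open subset $U\subseteq V$ such that, for all $K$ and $\Sigma$, the points of $U(\Qbar)$ isogenous to an abelian variety over $K$ that is semistable outside $\Sigma$ have bounded degree.
\end{theorem}

For curves we obtain finiteness. Let $\cH_n(K)$ be defined like $\cH(K,\Sigma)$, with the condition on the reduction of $A$ replaced by $A[n]\subseteq A(K)$. It contains the orbits of all $K$-rational points of the universal abelian variety of level $n$.

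\begin{theorem}\label{curves}
There is $n_0=n_0(g)$ with the following property. Let $\cC\subseteq\cA$ be an irreducible closed curve defined over $\Qbar$ that is not weakly special. Then $\cC\cap\cH_n(K)$ is finite for every number field $K$ and every $n\geq n_0$.
\end{theorem}

Any single orbit of an algebraic point lies in $\cH_n(K)$ for a suitable $K$, so this contains Pink's conjecture for curves and orbits over $\Qbar$. Some lower bound on the level is necessary, since modular curves of small level are rational.

We point out two limitations. For $X$ of higher dimension, Theorems \ref{main} and \ref{isog} reduce the problem to one about rational points on finitely many Hecke translates, and we prove nothing new about those. Also, we do not know how to make $D$ independent of $\Sigma$.

We write $G_K$ for the absolute Galois group of $K$. Constants implied by $\ll$ depend only on $g$.

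\section{Proof of Theorems \ref{generic} and \ref{curves}}

In this section we assume Theorems \ref{main} and \ref{isog}. We recall two facts from \cite{SGA7}. If $A$ is semistable at a place $v\nmid\ell$, then inertia at $v$ acts unipotently on the $\ell$-adic Tate module. If $A[n]\subseteq A(K)$ with $n\geq3$, then $A$ is semistable at all places not dividing $n$.

\begin{lemma}\label{fields}
\begin{enumerate}
\item All homomorphisms between two abelian varieties of dimension $g$ over a number field $k$ are defined over an extension of degree $\ll1$. If both varieties are semistable, they are defined over a finite extension depending only on $g$ and $k$.
\item There is a finite extension of $K$, depending only on $g$, $K$ and $\Sigma$, over which every abelian variety of dimension $g$ over $K$ that is semistable outside $\Sigma$ is semistable everywhere and has all its endomorphisms defined.
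\end{enumerate}
\end{lemma}

\begin{proof}
The group $G_k$ acts on the geometric homomorphisms, a lattice of rank at most $4g^2$, through a finite group. Its order is $\ll1$ by Minkowski's theorem. In the semistable case each inertia group acts unipotently, hence trivially, and Hermite's theorem gives (1).

For (2), note that $A$ is semistable over $K(A[12])$. For $v\in\Sigma$ the field $K_v$ has finitely many extensions of degree at most $|\GL_{2g}(\Z/12\Z)|$. By Krasner's lemma there is a finite Galois extension of $K$ whose completions above each $v\in\Sigma$ contain all of them. Over this extension $A$ is semistable, and we apply (1).
\end{proof}

We start with Theorem \ref{generic}. Let $Z_0$ be the Zariski closure of the union of the weakly special subvarieties of positive dimension contained in $V$. The adjoint group of $S$ is simple and $V\neq S$ is Hodge generic, so $Z_0\neq V$ by a theorem of Ullmo \cite{Ullmo}. Weakly special subvarieties are components of images of fibres of Shimura morphisms, and these morphisms are defined over $\Qbar$. Thus $\mathrm{Aut}(\C/\Qbar)$ permutes them and $Z_0$ is defined over $\Qbar$.

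Let $k$ be a number field of definition of $V$, and let $U$ be the complement in $V$ of the finitely many conjugates of $Z_0$ over $k$. We may assume $k\subseteq K$. If $X$ is the image of $V$ under the zero section, then the image of $U$ does not meet $X^{\ws}$, and Theorem \ref{main} gives the claim.

\medskip

We turn to Theorem \ref{curves}. Nadel \cite{Nadel} proved that, for $n$ large in terms of the dimension, a principally polarised abelian variety with full level $n$ structure over the function field of a complex curve of genus at most $1$ is isotrivial. The same holds without a principal polarisation, as one sees by passing from $B$ to $(B\times B^\vee)^4$, which has one by Zarhin's trick. We choose $n_0\geq3$ so that this applies in dimension $g$ for all $n\geq n_0$.

Suppose that $\cC\cap\cH_n(K)$ is infinite, and choose $A$, $P$, $\varphi$, $m$ for each of its points. Every such $A$ is semistable outside the set $\Sigma$ of places dividing $n$. Keeping these data, we enlarge $K$ so that $\cC$ is defined over $K$ and, by Lemma \ref{fields}, every $A$ is semistable with all its endomorphisms defined over $K$.

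Assume first that $\cC$ lies in a fibre $B$, which we may take to be defined and semistable over $K$. By Lemma \ref{fields} all the $\varphi$ are defined over one number field $L$, so our points lie in the division hull of $B(L)$. By the Mordell--Lang theorem for curves \cite{Fal,Ray83}, $\cC$ is a translate of an elliptic curve. It is then weakly special, a contradiction.

Assume now that $\cC$ is not in a fibre. Since $\cC^{\ws}$ is empty, our points have bounded degree by Theorem \ref{main}. By Lemma \ref{fields}, the number of conjugates of $H=\ker\varphi$ is bounded as well. Theorem \ref{isog} therefore gives a single integer $N$ such that, for each of our points, the quotient of $B$ by some subgroup of $B[N]$ is isomorphic to an abelian variety $A'=A/H'$ over $K'$ with $A'[n]\subseteq A'(K')$. Both $A'$ and its dual are isogenous to $A$ over $K'$, so every polarisation of $A'$ is defined over $K'$.

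Take a connected finite \'etale cover $\widetilde\cC$ of the normalisation of $\cC$ on which the pull-back $\cB$ of the universal family has constant $Nn$-torsion. There is one subgroup $\Delta\subseteq\cB[N]$ such that infinitely many fibres of $\cB/\Delta$ are of the form $A'$. Choosing a polarisation and a basis of the $n$-torsion of $\cB/\Delta$, we get a morphism $\mu$ from $\widetilde\cC$ to a fine moduli scheme over $\Q$, and $\mu$ sends infinitely many points to $K'$-rational points. It is not constant, because an isogeny class contains only countably many points of $S(\C)$.

By Faltings's theorem \cite{Fal}, the closure of the image of $\mu$ is a curve of geometric genus at most $1$. It carries a non-isotrivial abelian scheme with full level $n$ structure, which contradicts the choice of $n_0$. This proves Theorem \ref{curves}.

\section{Preliminaries}

\subsection{Lattices}

Let $V$ be a $\Q_\ell$-vector space of dimension $r$ and $\Lambda\subseteq V$ a lattice. We normalise the valuation $v_\ell$ on $\overline{\Q}_\ell$ by $v_\ell(\ell)=1$.

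\begin{lemma}\label{hull}
Let $\cS\subseteq\End(V)$ be a set of operators that map some common lattice into itself, and suppose that $\ell^k x\Lambda\subseteq\Lambda$ for all $x\in\cS$, where $k\geq0$. Then the smallest $\cS$-stable lattice containing $\Lambda$ lies in $\ell^{-(r-1)k}\Lambda$.
\end{lemma}

\begin{proof}
Choose a basis $e_1,\dots,e_r$ of an $\cS$-stable lattice such that $\Lambda=\bigoplus\ell^{a_i}\Z_\ell e_i$, with $a_1\leq\dots\leq a_r$. The matrix of any $x\in\cS$ satisfies
$$
v_\ell(x_{ij})\geq\max\{0,a_i-a_j-k\}.
$$
Put $b_1=a_1$ and $b_{i+1}=b_i+\max\{0,a_{i+1}-a_i-k\}$. Then $b_i-b_j\leq\max\{0,a_i-a_j-k\}$ for all $i,j$, so $\bigoplus\ell^{b_i}\Z_\ell e_i$ is $\cS$-stable. Moreover $0\leq a_i-b_i\leq(r-1)k$.
\end{proof}

We call $\gamma\in\GL(V)$ \emph{small} if all its eigenvalues $\alpha$ satisfy $v_\ell(\alpha-1)>1/(\ell-1)$. Suppose that $\gamma$ preserves a lattice $T$. If $\gamma$ is small, then it is unipotent on $T/\ell T$ and so topologically generates a pro-$\ell$ group. In the other direction, $\gamma$ is small if it is unipotent or if it is trivial on $T/\ell^2T$. When $\ell>r+1$ it is enough that $\gamma$ be unipotent on $T/\ell T$, because then $v_\ell(\alpha-1)\geq1/r$.

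\begin{lemma}\label{root}
If $\gamma$ is small and $\gamma^{\ell^k}\Lambda=\Lambda$, then $\ell^{r^2k}\gamma\Lambda\subseteq\Lambda$.
\end{lemma}

\begin{proof}
Put $q=\ell^k$. Let $R$ be the quotient of $\Z_\ell[t]$ by the characteristic polynomial of $\gamma$, and let $\alpha_1,\dots,\alpha_r$ be the eigenvalues. The determinant of $1,t^q,\dots,t^{(r-1)q}$ in the basis $1,t,\dots,t^{r-1}$ of $R$ is
$$
\prod_{i<j}\ \prod_{\zeta^q=1,\ \zeta\neq1}(\alpha_j-\zeta\alpha_i).
$$
Indeed, for distinct $\alpha_i$ it is a quotient of two Vandermonde determinants, and both sides are polynomials in the $\alpha_i$. As $\gamma$ is small, $v_\ell(\alpha_j-\zeta\alpha_i)=v_\ell(1-\zeta)$, so each inner product has valuation $k$. Hence $\ell^{kr(r-1)/2}\gamma\in\Z_\ell[\gamma^q]$.
\end{proof}

\subsection{Inertia at $\ell$}

In this subsection $\ell\geq7$. Let $W$ be the ring of Witt vectors of $\overline{\F}_\ell$, let $I$ be the absolute Galois group of $W[1/\ell]$ and let $I^{w}$ be its wild inertia subgroup. A $\Q_\ell$-representation of $I$ is called \emph{admissible} if it has a stable filtration whose graded pieces are rational Tate modules of $\ell$-divisible groups over $W$. These pieces are crystalline, with Hodge--Tate weights in $\{0,1\}$.

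We say that a $\Z_\ell[I]$-module has \emph{weights in $[a,b]$} if it is a subquotient of a stable lattice in a crystalline representation with Hodge--Tate weights in $[a,b]$. If $M=T_1/T_2$ and $M'=T_1'/T_2'$ have weights in $[a,b]$ and $[a',b']$, then $\Hom_{\Z_\ell}(M,M')$ has weights in $[a'-b,b'-a]$, since it embeds in $\Hom(T_1,T_1')/\Hom(T_1,T_2')$.

\begin{lemma}\label{FL}
If a finite module has weights in $[-2,2]$ and all its Jordan--H\"older factors are trivial, then $I$ acts trivially on it.
\end{lemma}

\begin{proof}
The interval has length at most $\ell-2$. By Fontaine and Laffaille \cite{FL}, there is an exact equivalence between the finite modules with these weights and the filtered Dieudonn\'e modules of finite length with jumps in the same interval, and morphisms of the latter are strict. Our module therefore corresponds to one whose only jump is $0$. This is a $W$-module with a bijective Frobenius. The residue field being algebraically closed, it is a sum of modules $W/\ell^jW$, and these give trivial representations.
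\end{proof}

Fix $r\geq1$ and put $f=r!$. Let $E$ be the unramified extension of $\Q_\ell$ of degree $f$, with ring of integers $\cO$ and Frobenius automorphism $\phi$. Let $\chi:I\to\cO^\times$ be the Lubin--Tate character. It is surjective, $\chi(I^{w})=1+\ell\cO$, and its reduction is a fundamental character of level $f$. For $a=(a_0,\dots,a_{f-1})\in\{-1,0,1\}^f$ we set
$$
\chi_a=\prod_{j=0}^{f-1}(\phi^j\circ\chi)^{a_j},
$$
and we call $\eta_a:I\to\cO^\times$ the Teichm\"uller lift of the reduction of $\chi_a$. The $\Q_\ell$-representation $E(\chi_a)$ is crystalline and its Hodge--Tate weights are the $a_j$.

\begin{lemma}\label{twist}
Let $a\neq0$.
\begin{enumerate}
\item The order of $\eta_a$ is at least $\ell-1$.
\item If $M$ is an $\cO[I]$-module such that $M$ and $M\otimes\eta_a$ both have weights in $[0,1]$, then $\ell M=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reduction of $\chi$ has order $\ell^f-1$, and that of $\chi_a$ is its power with exponent $\sum a_j\ell^j$. This exponent is non-zero and has absolute value at most $(\ell^f-1)/(\ell-1)$, which gives (1).

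For (2), suppose $\ell M\neq0$. By Nakayama's lemma this remains true for $M/\ell^2M$, so we may assume $\ell^2M=0$. The $\cO$-multiples of the identity form a submodule of $\Hom_{\Z_\ell}(M,M\otimes\eta_a)$ isomorphic to $(\cO/\ell^2)(\eta_a)$, which therefore has weights in $[-1,1]$. It follows that
$$
\Hom_{\cO}\bigl(\cO(\chi_a),(\cO/\ell^2)(\eta_a)\bigr)=(\cO/\ell^2)(\eta_a\chi_a^{-1})
$$
has weights in $[-2,2]$. Its Jordan--H\"older factors are trivial, so $\chi_a\equiv\eta_a$ modulo $\ell^2$ by Lemma \ref{FL}. Restricting to $I^{w}$, on which $\eta_a$ is trivial, we find that $\sum a_jx^{\ell^j}=0$ for all $x\in\F_{\ell^f}$. This forces $a=0$.
\end{proof}

\begin{proposition}\label{local}
Let $\rho:I\to\GL(V)$ be admissible of dimension $r$, and let $\Lambda\subseteq V$ be a lattice stable under $I^{w}$. Then
\begin{enumerate}
\item either $\Lambda$ is stable under $I$ or its orbit has at least $\ell-1$ elements;
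\item $\ell^{r^3}\rho(\sigma)\Lambda\subseteq\Lambda$ for all $\sigma\in I$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Schur--Zassenhaus theorem, $\rho(I)=\rho(I^{w})\rtimes C$ with $C$ finite cyclic of order prime to $\ell$. Let $c:I\to C$ be the projection. The group $C$ is diagonalisable on $V_E=V\otimes E$. Let $\psi$ run over the characters that occur, viewed also as characters of $I$, and let $e_\psi$ be the corresponding projectors. The reductions of the $\psi$ are the Jordan--H\"older factors of the reduction of $V_E$. By Raynaud's theorem on tame inertia (\cite{Ray74}, Corollaire 3.4.4), each $\psi$ equals $\eta_a$ for some $a\in\{0,1\}^f$. So the ratio of two distinct $\psi$ is one of the characters of Lemma \ref{twist}.

Suppose that the stabiliser $C'$ of $\Lambda$ in $C$ has index less than $\ell-1$. By Lemma \ref{twist}(1) the $\psi$ remain distinct on $C'$. Then $e_\psi=|C'|^{-1}\sum_{x\in C'}\psi(x)^{-1}x$ preserves $\Lambda\otimes\cO$, and so does $C$. This proves (1).

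For (2), let $R\subseteq\End(V_E)$ be the $\cO$-span of $\rho(I^{w})$. It is a finitely generated $\cO$-module and it maps $\Lambda\otimes\cO$ into itself. We make $I$ act on $\End(V_E)$ by
$$
\sigma*x=\rho(\sigma)\,x\,c(\sigma)^{-1}.
$$
As $C$ normalises $\rho(I^{w})$, this action preserves $R$. It also preserves each summand $U_\psi=\End(V_E)e_\psi$, which is a sum of copies of $V_E\otimes\psi^{-1}$. Fix $\psi$ and put $U'=\bigoplus_{\psi'\neq\psi}U_{\psi'}$. We have an isomorphism of $\cO[I]$-modules
$$
M:=Re_\psi/(R\cap U_\psi)\ \cong\ R(1-e_\psi)/(R\cap U').
$$
The filtration of $V$ induces a filtration of length at most $r$ on the left-hand side. Together with the decomposition of $U'$, it induces one of length at most $r^2$ on the right-hand side. Refining the first by the second, we get a filtration of $M$ with at most $r^3$ graded pieces. For each piece $M_j$ there is $\psi'\neq\psi$ such that $M_j\otimes\psi$ and $M_j\otimes\psi'$ both have weights in $[0,1]$. By Lemma \ref{twist}(2), $\ell M_j=0$.

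Thus $\ell^{r^3}M=0$. Since $1\in R$, this gives $\ell^{r^3}e_\psi\in R$. This holds for every $\psi$, so $\ell^{r^3}\rho(I)\subseteq R$.
\end{proof}

\subsection{Tate modules}\label{tate}

\begin{definition}\label{defss}
Let $T=\prod_\ell T_\ell$ be a free $\widehat\Z$-module of rank $r$ with a continuous action of $G_K$, and put $V_\ell=T_\ell\otimes\Q$. We call $T$ \emph{semistable} if, for every $\ell$,
\begin{enumerate}
\item the inertia groups at the finite places not dividing $\ell$ act unipotently on $V_\ell$;
\item if $\ell\geq7$ is unramified in $K$, then $V_\ell$ is admissible for the inertia groups above $\ell$.
\end{enumerate}
A \emph{lattice} in $T\otimes\Q$ is a product of lattices $\Lambda_\ell\subseteq V_\ell$ with $\Lambda_\ell=T_\ell$ for almost all $\ell$.
\end{definition}

A pair $M=(A,P)$, made of an abelian variety and a point on it, is a $1$-motive (\cite{Del}, \S10.1). A morphism $(A,P)\to(A',P')$ is a pair $(h,u)\in\Hom(A,A')\times\Z$ with $h(P)=uP'$. The Tate module $T(M)$ is the inverse limit of the groups
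$$
M[N]=\{(R,a)\in A(\Qbar)\times\Z: NR=aP\}\big/\,\Z\,(P,N).
$$
It is an extension of the trivial module $\widehat\Z$ by the Tate module $T(A)$.

A morphism $(h,u)$ that kills $M[N]$ is divisible by $N$. Indeed, it has the form $(Nh',Nu')$, and evaluating at an element $(R,1)$ gives $h'(P)=u'P'$. Consequently, a rational multiple of a morphism that maps $T(M)$ into $T(M')$ is itself a morphism.

If $A$ is semistable over $K$ and $P\in A(K)$, then $T(A)$ and $T(M)$ are semistable. We have already recalled condition (1). For (2), the $\ell$-adic Tate module of $A$ has a filtration whose pieces come from a torus, an abelian scheme over $W$ and a constant group \cite{SGA7}.

\subsection{Uniformisation}

We identify the Siegel space $\mathbb{H}_g$ with the set of complex structures on $\R^{2g}$ polarised by the standard symplectic form. The uniformisation
$$
\pi:\R^{2g}\times\mathbb{H}_g\longrightarrow\cA(\C)
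$$
sends $(b,\tau)$ to the class of $b$ in the torus $\R^{2g}/\Z^{2g}$ with complex structure $\tau$. The group $\R^{2g}\rtimes\Sp_{2g}(\R)$ acts on the source by $(w,\gamma)\cdot(b,\tau)=(w+\gamma b,\gamma\tau)$. This action is semialgebraic and real analytic.

Let $\cF_0$ be a finite union of $\Sp_{2g}(\Z)$-translates of Siegel's fundamental domain that maps onto $S(\C)$, and put $\cF=[0,1)^{2g}\times\cF_0$. The next lemma is a special case of Orr's quantitative Siegel property. What matters for us is that the bound does not depend on a point of $\cF_0$.

\begin{lemma}[\cite{Orr18}, Theorem 1.1]\label{siegel}
Let $\gamma\in\Sp_{2g}(\Q)$ and $N\geq1$ be such that $N\gamma$ has integer entries and $\gamma\cF_0\cap\cF_0\neq\emptyset$. Then the entries of $\gamma$ have absolute value $\ll N^{2g}$.
\end{lemma}

We also need Gao's Ax--Lindemann theorem (\cite{GaoAL}, Theorem 1.2). The passage from complex algebraic sets to real semialgebraic arcs is Lemma 4.1 of \cite{PT}.

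\begin{lemma}\label{AL}
Let $X\subseteq\cA$ be a closed subvariety and let $z:(0,1)\to\pi^{-1}(X)$ be non-constant, real analytic and semialgebraic. Then the image of $\pi\circ z$ lies in a weakly special subvariety of positive dimension contained in $X$.
\end{lemma}

\section{O-minimality and rational points}

Definable will mean definable in the o-minimal structure $\R_{\mathrm{an,exp}}$. Peterzil and Starchenko \cite{PS} proved that the restriction of $\pi$ to $\cF$ is definable. We use the counting theorem in the following form, which is uniform in families.

\begin{proposition}[\cite{HP16}, Corollary 7.2]\label{HP}
Let $(Z_t)$ be a definable family of subsets of $\R^a\times\R^b$, and let $\epsilon>0$. There is a constant $c$ with the following property. Let $T\geq1$, and let $Y\subseteq\R^b$ be a set of more than $cT^\epsilon$ points $z$ such that, for one fixed $t$, we have $(\xi,z)\in Z_t$ for some $\xi\in\Q^a$ of height at most $T$. Then there is a continuous definable path $(\beta_1,\beta_2):[0,1]\to Z_t$ such that $\beta_1$ is semialgebraic and real analytic on $(0,1)$, $\beta_2$ is not constant, and $\beta_2(0)\in Y$.
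\end{proposition}

Let $y,y'\in\cA(\C)$ correspond to $(B,\lambda,Q)$ and $(B',\lambda',Q')$. We say that $y'$ is \emph{$N$-linked} to $y$ if there is an isogeny $h:B\to B'$ with
\begin{equation}\label{linked}
h^*\lambda'=N^2\lambda\quad\text{and}\quad h(Q)=NQ'.
\end{equation}

\begin{proposition}\label{count}
For all $\delta$ and $\epsilon>0$ there is $c=c(g,\delta,\epsilon)$ with the following property. Let $X\subseteq\cA$ be defined by forms of degree at most $\delta$, let $y\in\cA(\C)$ and let $N\geq1$. Any set of more than $cN^\epsilon$ points of $X$ that are $N$-linked to $y$ meets a weakly special subvariety of positive dimension contained in $X$.
\end{proposition}

\begin{proof}
The varieties $X$ in question form an algebraic family. Hence the sets
$$
Z_{X,x}=\bigl\{(\xi,z)\in(\R^{2g}\rtimes\Sp_{2g}(\R))\times\cF:\ z=\xi\cdot x,\ \pi(z)\in X\bigr\},\qquad x\in\cF,
$$
form a definable family.

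Let $x=(b,\tau)\in\cF$ be a lift of $y$, and let $z=(b',\tau')\in\cF$ be a lift of a point $y'$ in the given set. Write the integer matrix of the isogeny in \eqref{linked} as $N\gamma$. Then $\gamma\in\Sp_{2g}(\Q)$ and $\gamma\tau=\tau'$, while $w=b'-\gamma b$ lies in $N^{-1}\Z^{2g}$. So $((w,\gamma),z)\in Z_{X,x}$, and $(w,\gamma)$ has height $\ll N^{2g+1}$ by Lemma \ref{siegel}.

We apply Proposition \ref{HP} with exponent $\epsilon/(2g+1)$. If $c$ is large enough, we get a non-constant path $\beta_2=\beta_1\cdot x$ in $\pi^{-1}(X)$ that starts at one of our lifts $z$. On $(0,1)$ it is semialgebraic and real analytic, so Lemma \ref{AL} applies. The weakly special subvariety that it provides is closed, and hence contains $\pi(z)$.
\end{proof}

\section{The main estimate}

\begin{proposition}\label{mainest}
Let $r\geq1$. There is a finite extension $K'$ of $K$, depending only on $r$ and $K$, with the following property. Let $T$ be a semistable module of rank $r$ and let $\Lambda\subseteq T\otimes\Q$ be a lattice whose $G_K$-orbit has $s$ elements. Then there are a positive integer $N\leq s^{6r^7}$ and a $G_{K'}$-stable lattice $\Lambda'$ with
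$$
\Lambda\subseteq\Lambda'\subseteq N^{-1}\Lambda.
$$
\end{proposition}

We call a prime $\ell$ \emph{good} if $\ell>\max\{5,r+1\}$ and $\ell$ is unramified in $K$. The remaining primes form a finite set depending only on $r$ and $K$.

Let $G_\ell$ be the image of $G_K$ in $\GL(T_\ell)$ and let $G_\ell^+$ be the subgroup generated by its small elements. It is open and normal, and it contains the images of all inertia groups at finite places not dividing $\ell$. If $\ell$ is good, it contains every pro-$\ell$ subgroup of $G_\ell$. For good $\ell$ we let $H_\ell$ be the subgroup generated by $G_\ell^+$ and the images of all inertia groups above $\ell$. For the other primes we put $H_\ell=G_\ell^+$. In both cases $H_\ell$ is normal in $G_\ell$.

The first lemma follows Serre \cite{Serre13}.

\begin{lemma}\label{unram}
There is a finite extension $K'$ of $K$, depending only on $r$ and $K$, such that the image of $G_{K'}$ in $G_\ell$ lies in $H_\ell$ for every $\ell$.
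\end{lemma}

\begin{proof}
Let $L_\ell/K$ be the extension with group $G_\ell/H_\ell$. If $\ell$ is not good, then $L_\ell/K$ has degree at most $|\GL_r(\Z/\ell^2\Z)|$ and is unramified at the finite places not dividing $\ell$. Hermite's theorem leaves finitely many possibilities for it.

If $\ell$ is good, then $L_\ell/K$ is unramified at all finite places. Its group has order prime to $\ell$ and is a quotient of a subgroup of $\GL_r(\F_\ell)$. By the Frattini argument and the Schur--Zassenhaus theorem, it is a quotient of a subgroup of $\GL_r(\F_\ell)$ of order prime to $\ell$. Such a subgroup lifts to characteristic $0$, so by Jordan's theorem it has an abelian normal subgroup of index at most some $J(r)$. Thus $L_\ell$ lies in the narrow Hilbert class field of an extension of $K$ of degree at most $J(r)$ that is unramified at all finite places. There are finitely many of these class fields.

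We take for $K'$ the compositum of all the fields that can occur.
\end{proof}

Let $\ell^{k_\ell}$ be the exact power of $\ell$ dividing the order of the permutation group induced by $G_K$ on the orbit of $\Lambda_\ell$. Almost all $k_\ell$ vanish. The number $\ell^{k_\ell}$ need not divide $s$, but the product of these numbers can still be bounded.

\begin{lemma}\label{average}
We have $\prod_\ell\ell^{k_\ell}\leq s^{4r^4}$.
\end{lemma}

\begin{proof}
Put $e=r^2$ and $t=2e^2$. We say that $(\sigma_1,\dots,\sigma_t)\in G_K^t$ is a \emph{base at $\ell$} if every element of $G_K$ fixing $\sigma_1\Lambda_\ell,\dots,\sigma_t\Lambda_\ell$ fixes each lattice in the orbit of $\Lambda_\ell$. We claim that, for each $\ell$, a random tuple (for the Haar measure) is a base at $\ell$ with probability at least $1/2$.

Consider the $G_K$-stable lattice $\mathcal{L}=\sum_{\sigma}\End(\sigma\Lambda_\ell)$ in $\End(V_\ell)$, and let $W_\sigma$ be the image of $\End(\sigma\Lambda_\ell)$ in $\mathcal{L}/\ell\mathcal{L}$. This space has dimension $e$, so it is spanned by $W_{\tau_1},\dots,W_{\tau_e}$ for some $\tau_j\in G_K$. It is then spanned by $W_{\sigma\tau_1},\dots,W_{\sigma\tau_e}$ for every $\sigma$. Hence, given a proper subspace, a random $W_\sigma$ fails to lie in it with probability at least $1/e$. The expected number of independent draws needed to span $\mathcal{L}/\ell\mathcal{L}$ is therefore at most $e^2$. By Markov's inequality and Nakayama's lemma, we have $\sum_{j\leq t}\End(\sigma_j\Lambda_\ell)=\mathcal{L}$ with probability at least $1/2$.

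Each $\End(\sigma\Lambda_\ell)$ is self-dual for the trace form. Taking duals in the last equality, we get
$$
\bigcap_{j\leq t}\End(\sigma_j\Lambda_\ell)=\bigcap_{\sigma\in G_K}\End(\sigma\Lambda_\ell),
$$
which proves the claim.

Averaging with the weights $k_\ell\log\ell$, we find a single tuple such that the product of the $\ell^{k_\ell}$, over the primes at which it is a base, is at least $\bigl(\prod_\ell\ell^{k_\ell}\bigr)^{1/2}$. The common stabiliser of $\sigma_1\Lambda,\dots,\sigma_t\Lambda$ has index at most $s^t$ in $G_K$. At each of those primes it acts trivially on the orbit of $\Lambda_\ell$, so its index is divisible by $\ell^{k_\ell}$. Hence $\prod_\ell\ell^{k_\ell}\leq s^{2t}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainest}]
Let $\Lambda_\ell^+$ be the smallest $G_\ell^+$-stable lattice containing $\Lambda_\ell$, and put $\Lambda^+=\prod_\ell\Lambda_\ell^+$. A small element $\gamma\in G_\ell$ generates a pro-$\ell$ group, so $\gamma^{\ell^{k_\ell}}$ fixes $\Lambda_\ell$. Lemmas \ref{root} and \ref{hull} give
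\begin{equation}\label{step1}
\Lambda_\ell^+\subseteq\ell^{-r^3k_\ell}\Lambda_\ell.
\end{equation}
Since $G_\ell^+$ is normal, it fixes every lattice in the orbit of $\Lambda_\ell^+$. For the same reason the stabiliser of $\Lambda$ fixes $\Lambda^+$, so the orbit of $\Lambda^+$ has at most $s$ elements.

Let $\mathcal{P}$ be the finite set of good primes $\ell$ such that some inertia group $I_\ell$ above $\ell$ moves $\Lambda_\ell^+$. Wild inertia at a good prime $\ell$ maps into $G_\ell^+$, so Proposition \ref{local} applies to $\Lambda_\ell^+$. For $\ell\in\mathcal{P}$, the orbit of $\Lambda_\ell^+$ under $I_\ell$ thus has at least $\ell-1$ elements. On the other hand, for $p\neq\ell$ the group $I_\ell$ maps into $G_p^+$, and so acts trivially on the orbit of $\Lambda_p^+$. A product $\prod_{\ell\in\mathcal{P}}\iota_\ell$ with $\iota_\ell\in I_\ell$ therefore sends $\Lambda_\ell^+$ to $\iota_\ell\Lambda_\ell^+$ for each $\ell\in\mathcal{P}$. It follows that $\prod_{\ell\in\mathcal{P}}(\ell-1)\leq s$, whence
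\begin{equation}\label{step2}
\prod_{\ell\in\mathcal{P}}\ell\leq s^2.
\end{equation}

Finally, let $\Lambda'_\ell$ be the smallest $H_\ell$-stable lattice containing $\Lambda_\ell^+$. For $\ell\notin\mathcal{P}$ it equals $\Lambda_\ell^+$. For $\ell\in\mathcal{P}$ we apply Lemma \ref{hull} to the union of $G_\ell^+$ and the images of the inertia groups above $\ell$. By Proposition \ref{local}(2) we may take $k=r^3$, and we get $\Lambda'_\ell\subseteq\ell^{-r^4}\Lambda_\ell^+$.

The lattice $\Lambda'=\prod_\ell\Lambda'_\ell$ is $G_{K'}$-stable by Lemma \ref{unram}. By \eqref{step1} it lies in $N^{-1}\Lambda$, where
$$
N=\Bigl(\prod_\ell\ell^{k_\ell}\Bigr)^{r^3}\Bigl(\prod_{\ell\in\mathcal{P}}\ell\Bigr)^{r^4}.
$$
Lemma \ref{average} and \eqref{step2} show that $N\leq s^{4r^7+2r^4}\leq s^{6r^7}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isog}]
Enlarging $K$ does not increase $s$, so by Lemma \ref{fields} we may assume that $A$ is semistable. Finite subgroups of $A(\Qbar)$ correspond, compatibly with Galois action, to lattices containing $T(A)$. Proposition \ref{mainest} with $r=2g$ then gives $H'$ with $[H':H]\leq N^{2g}$, which is the first claim.

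Suppose that $A[n]\subseteq A(K)$. The operators $(\sigma-1)/n$, for $\sigma\in G_{K'}$, preserve $T(A)$ and map $\Lambda'$ into $n^{-1}\Lambda'$. By Lemma \ref{hull}, applied at each prime dividing $n$, they preserve a lattice $\Lambda''$ with $\Lambda'\subseteq\Lambda''\subseteq n^{-2g}\Lambda'$. Then $G_{K'}$ preserves $\Lambda''$ and acts trivially on $\Lambda''/n\Lambda''$. The subgroup corresponding to $\Lambda''$ has the required properties.
\end{proof}

\section{Proof of Theorem \ref{main}}

We are free to replace $K$ by a finite extension depending only on $g$, $K$ and $\Sigma$. By Lemma \ref{fields}, it is thus enough to consider points $y\in X\cap\cH(K,\Sigma)$ for which $A$ is semistable everywhere and has all its endomorphisms defined over $K$. Let $K'$ be the field given by Proposition \ref{mainest} for $r=2g+1$, and put $\kappa_0=6r^7$.

Fix such a point $y\notin X^{\ws}$, with its data $(B,\lambda,Q)$ and $A$, $P$, $\varphi$, $m$, and let $d=[K(y):K]$. As $S$ is a fine moduli space, $(B,\lambda,Q)$ is defined over $K(y)$. Put $M=(A,P)$ and $M_y=(B,Q)$. The pair $\Phi=(\varphi,m)$ is a morphism $M\to M_y$ that induces an isomorphism of rational Tate modules. We consider the lattice
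$$
\Lambda=\Phi^{-1}\bigl(T(M_y)\bigr)\subseteq T(M)\otimes\Q.
$$
For $\sigma\in G_K$ we have $\sigma\Lambda=(\Phi^\sigma)^{-1}\bigl(T(M_y^\sigma)\bigr)$. By Lemma \ref{fields}, $\varphi$ is defined over an extension of $K(y)$ of degree $\ll1$, so the orbit of $\Lambda$ has $\ll d$ elements. Proposition \ref{mainest} provides an integer
\begin{equation}\label{boundN}
N\ll d^{\kappa_0}
\end{equation}
and a $G_{K'}$-stable lattice $\Lambda'$ between $\Lambda$ and $N^{-1}\Lambda$.

Let $\sigma\in G_{K'}$. Then
$$
N\Lambda\subseteq N\Lambda'=\sigma(N\Lambda')\subseteq\sigma\Lambda,
$$
which means that $N\Phi^\sigma\Phi^{-1}$ maps $T(M_y)$ into $T(M_y^\sigma)$. By \S\ref{tate} it is a morphism. In other words, $h=N\varphi^\sigma\varphi^{-1}$ is an isogeny $B\to B^\sigma$ with $h(Q)=NQ^\sigma$. Moreover, the polarisation $\varphi^*\lambda$ of $A$ is defined over $K$, because all endomorphisms of $A$ are. Hence $(\varphi^\sigma)^*\lambda^\sigma=\varphi^*\lambda$, and so $h^*\lambda^\sigma=N^2\lambda$.

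We have shown that every conjugate of $y$ over $K'$ is $N$-linked to $y$. There are at least $d/[K':K]$ such conjugates and all of them lie on $X$. Since $y\notin X^{\ws}$, none of them lies on a weakly special subvariety of positive dimension contained in $X$. Proposition \ref{count} with $\epsilon=1/(2\kappa_0)$, together with \eqref{boundN}, gives
$$
\frac{d}{[K':K]}\leq c\,N^{\epsilon}\ll c\,d^{1/2},
$$
where $c$ depends only on $g$ and $\delta$. Therefore $d\ll c^2[K':K]^2$, and Theorem \ref{main} is proved.

\end{document}
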